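# Strongly connected components of randomly oriented planar maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** Orient the edges of a uniform planar map with $n$ edges independently at random. We prove that the vertices at two random corners are strongly connected with probability asymptotic to $Cn^{1/2-\theta}$. Here $\theta=\frac3\pi\arccos\frac w2=0.91623\ldots$, and $w$ is the real root of $w^3+2w^2-w-3$. The exponent is transcendental, and it is the same for every isotropic self-dual resistor–diode model with a positive density of diodes. Through the KPZ relation it predicts the dimension $1.8035\ldots$ for critical strongly connected clusters on planar lattices.

## 1 Introduction

Random orientations, and more generally random resistor–diode networks [Red82, Gri01], are percolation models in which connectivity is not symmetric. One-way questions reduce to ordinary percolation. If each edge of a graph is oriented by a fair coin, then the set reachable from a vertex has the law of its bond percolation cluster at $p=1/2$ [McD81].

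This reduction does not describe *strong connectivity*, the event that each of two vertices can be reached from the other. Simulations in [NMV+18] indicate that critical strongly connected clusters form a universality class of their own. Their planar fractal dimension is about $1.80$, against $91/48$ for percolation. To our knowledge, no exact value has been proved or conjectured, either on a lattice or on random planar maps.

For ordinary percolation, exact exponents on random planar maps are known [AC15, BCM19], and they match the lattice exponents under the KPZ relation [KPZ88]. Some finer connectivity exponents have also been determined, namely the backbone exponent [NQSZ23] and the monochromatic three-arm exponent [Cai26]. These results concern a single undirected configuration.

In this paper we compute the strong connectivity exponent on random planar maps. By duality, this amounts to counting oriented annular maps with no non-contractible directed cycle. Di, Holden, Tu and Yu [DHTY26] study a complementary class, in which the *contractible* cycles are forbidden. Like them, we encode an oriented map by a lattice walk of boundary lengths. Our walk differs from theirs, and we do not use their theorems.

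### 1.1 Main result and proof outline

Fix $\rho\in(0,1]$. Independently, each edge is *one-way* with probability $\rho$, in a uniformly chosen direction. Otherwise it is *two-way* or *blocked*, with equal probability. Thus $\rho=1$ gives a uniform orientation, and for $\rho=1/2$ the two directions of an edge are open independently. The excluded value $\rho=0$ is ordinary percolation.

Take a uniform rooted planar map with $n$ edges and a uniform corner of it. Let $p_n$ be the probability that the vertex at this corner is strongly connected to the root vertex.

**Theorem 1.1.** *Let $w$ be the real root of $w^3+2w^2-w-3$, and let $\theta=\frac3\pi\arccos\frac w2$. For each $\rho\in(0,1]$ there are $C_\rho,\varepsilon>0$ such that*
$$p_n=C_\rho\, n^{1/2-\theta}\big(1+O(n^{-\varepsilon})\big).$$
*The number $\theta$ is transcendental.*

In particular, the strongly connected component of the root has expected total degree of order $n^{3/2-\theta}=n^{0.58376\ldots}$.

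**Remark 1.2.** The KPZ relation for pure gravity converts the quantum weight $\Delta=(2\theta-1)/4$ into the Euclidean dimension
$$2-\frac{4\Delta^2+2\Delta}{3}=2-\frac{4\theta^2-1}{12}=1.80350\ldots,$$
in agreement with [NMV+18]. This is a prediction. We prove nothing about $\mathbb Z^2$.

The proof has three steps.

First, we contract the strongly connected components and encode the resulting acyclic map by a walk with signed weights. The contraction combines the splitting of an orientation into cyclic and acyclic parts [ELV98, KRS99] with the gasket decomposition [BBG12]. The recursion behind the walk is a form of the loop equations for the Potts model at $q=-1$; compare [ZJ00, BBM11].

Second, we pass to annular maps by marking a vertex. Their generating function is expressed through a pair of harmonic functions on two long rectangles, coupled along one side.

Third, we let the rectangles become infinitely long. The slowest decaying mode has rate $2\theta$, where
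$$\sin\frac{3\pi\theta}{2}+2\sin\frac{\pi\theta}{6}=0 .$$
This step uses Kondrat'ev's contour shift [Kon67] and the $T$-coercivity argument for sign-changing transmission problems [BCC12].

### 1.2 Future directions

The main remaining question is to prove Remark 1.2 on a lattice. One would also like to know the law of the size of the largest component. Theorem 1.1 suggests that this size is of order $n^{(5-2\theta)/4}$.

### Convention

Each edge has total weight $t$, and
$$s=t/2,\qquad c=\rho s,\qquad \delta=\sqrt{1-12t},\qquad \mu_0=2\theta=1.83\ldots$$
Each one-way state has weight $c$, and each of the other two states has weight $s-c$. For a Laurent series, $[\,\cdot\,]_-$ denotes the part with negative powers.

**Organization of the paper.** Section 2 introduces the annular generating functions. Section 3 gives the walk encoding and solves the disk case. Section 4 derives the transmission problem, and Section 5 analyzes it and proves Theorem 1.1.

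## 2 Preliminaries

Maps are rooted at a corner and may have loops and multiple edges. By [Tut63], the number $M_n$ of rooted maps with $n$ edges satisfies
$$M(t):=\sum_{n\ge0}M_nt^n=\frac{18t-1+\delta^3}{54t^2},\qquad M_n=\frac2{\sqrt\pi}12^nn^{-5/2}\big(1+O(n^{-1})\big).\tag{2.1}$$

Call an edge *cyclic* if it is two-way, or if it is one-way and its endpoints are strongly connected. The strongly connected components are the connected components of the cyclic edges. Call a vertex *free* if it meets no cyclic edge.

Planar duality exchanges two-way and blocked edges and rotates one-way edges, so it preserves weights. By Minty's lemma [Min66], a one-way edge lies on a directed cycle or in a directed cut, but not both. Hence an edge is cyclic exactly when its dual is not. It follows that two vertices are strongly connected exactly when no cycle of cyclic dual edges separates the corresponding dual faces.

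Let $a_k(t)$ be the total weight of maps whose root vertex is free and has degree $k$, with $a_0=1$. Let $G_{k,d}(t)$ be the total weight of such maps with a marked corner at a second free vertex of degree $d$, where no cycle of cyclic edges separates the two vertices.

**Lemma 2.1.**

(i) $G_{1,1}=(s+c)+(s+c)^2\sum_{n\ge0}M_n(1+2np_n)t^n$.

(ii) $(s+c)^2G_{k,k}\le G_{1,1}$ coefficientwise.

(iii) $G_{1,1}$ is analytic at every $t\ne1/12$ with $|t|\le1/12$.

*Proof.* For (i), the first term counts the map with one edge. In any other map, delete the two marked leaves, whose edges have weight $s+c$ each. If $n$ edges remain, the second leaf has $2n+1$ possible positions, two of which are in the root corner. Now apply duality.

For (ii), attach a leaf at each of the two marked corners.

For (iii), repeatedly remove unmarked leaves. A core with $e$ edges has $2e-2$ corners that can carry trees. Thus $G_{1,1}(t)=K(tT(t)^2)/T(t)^2$, where $T=1+tT^2$ counts plane trees and $K$ has nonnegative coefficients. By (i), $G_{1,1}(1/12)<\infty$. At the points in question we have $|tT(t)^2|<\frac1{12}T(\frac1{12})^2$, which gives the claim. ∎

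## 3 Encoding by a lattice walk

### 3.1 Reduction to acyclic maps

A *layer* is a map whose edges are blocked or one-way and which has no directed cycle. Give each non-root vertex of degree $d$ a formal weight $g_d$. Let $a_k[g]$ be the total weight of layers with root degree $k$, and put
$$A(m)=\sum_{k\ge0}a_k[g]\,m^{-k-1},\qquad U(m)=\sum_{d\ge1}g_d\,m^{d-1}.$$

**Lemma 3.1.** For the weights $g_d=\sum_k\binom{k+d-1}{k}a_k$ we have
$$a_k[g]=a_k,\qquad d\,\frac{\partial a_k[g]}{\partial g_d}=G_{k,d},\qquad U(m)=A(1-m).\tag{3.1}$$
For $t<1/12$, both $2^ka_k$ and $2^kG_{k,d}$ decay exponentially in $k$.

*Proof.* Take a map with a free root vertex. The *hull* of any other strongly connected component is that component, together with the contents of all its faces except the one containing the root. Hulls are nested or disjoint, and contracting the maximal ones gives a layer.

Conversely, each non-root vertex of a layer can be replaced by any map whose outer boundary edges are all cyclic. By duality, such maps with outer degree $k$ have total weight $a_k$. Once the first of $d$ half-edges is attached at the root corner, the others can be attached in $\binom{k+d-1}{k}$ ways.

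A second free vertex is its own maximal hull exactly when no cycle of cyclic edges separates it from the root. This proves the first two identities. The third is the binomial series.

Now substitute a hull of outer degree $k$ for a free root vertex of degree $k$. For fixed $k$ this is injective, so $\binom{2k-1}{k}a_k(1/12)^2\le M(1/12)$. A map counted by $a_k$ has at least $k/2$ edges, and marking a corner multiplies its weight by at most twice its number of edges. The last claim follows. ∎

### 3.2 The walk

For general weights $g$, let $T_{j,k}$ be the total weight of maps whose root vertex has $j$ *real* half-edges followed by $k$ *ghost* half-edges. An edge with a ghost end has weight $s$ and no state. The other edges obey the rules of a layer. Thus $T_{j,0}=a_j[g]$. Put
$$B(x)=\sum_{k\ge0}T_{0,k}\,x^{-k-1},\qquad X(m)=m+cA(m)-cU(m).$$
These are formal power series in $s$ with Laurent series as coefficients.

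**Proposition 3.2.** With $\operatorname{Res}$ denoting the residue at $m=0$,
$$cB(x)=\sum_{k\ge1}\frac{x^{-k}}k\operatorname{Res}X^k\,dm,\tag{3.2}$$
$$c(1+\rho)(xB-1)-\tfrac32c^2B^2=\sum_{k\ge1}\frac{x^{-k}}k\operatorname{Res}\,mX^k\,dm.\tag{3.3}$$

*Proof.* Let $Z(H)$ be the total weight of the admissible edge states on a graph $H$. Deletion–contraction for acyclic orientations gives $Z(H)=sZ(H\setminus e)+cZ(H/e)$ if $e$ is not a loop. A loop contributes the factor $s-c$. Turning the last real half-edge into a ghost therefore gives, for $j\ge1$,
$$T_{j-1,k+1}=T_{j,k}+c\sum_{i=0}^{j-2}T_{i,0}\,T_{j-2-i,k}-c\sum_{d\ge1}g_d\,T_{j+d-2,k}.\tag{3.4}$$
The first sum comes from loops with two real ends, and the second from contractions. So the number of real half-edges performs a nonnegative walk in the time variable $k$, with step series $X$.

If all half-edges at the root are ghosts, we can split along the first edge when it is a loop, and contract it otherwise. This gives
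$$T_{0,k+1}=s\sum_{i=0}^{k-1}T_{0,i}\,T_{0,k-1-i}+s\sum_{d\ge1}g_d\,T_{d-1,k}.\tag{3.5}$$
Combining (3.5) with the case $j=1$ of (3.4), we get
$$\sum_kT_{1,k}x^{-k-1}=(1+\rho)(xB-1)-cB^2 .$$

Let $\mathcal T=\sum_{j,k}T_{j,k}m^{-j-1}x^{-k-1}$. Equation (3.4) says that $[(x-X)\mathcal T]_-=A$ in the variable $m$. Since $[x-X]_-=-cA$, the product $(1-X/x)(1+c\mathcal T)$ has no negative powers of $m$. Taking logarithms, as in Spitzer's identity,
$$\log(1+c\mathcal T)=\sum_{k\ge1}\frac{x^{-k}}k[X^k]_- .$$
The coefficients of $m^{-1}$ and $m^{-2}$ are (3.2) and (3.3). ∎

### 3.3 The disk generating function

From now on the weights are those of Lemma 3.1. Put
$$W(x)=B(1-x),\qquad Y(x)=x-cB(x)+cW(x),\qquad D(x)=2sB(x)+sW(x)-x.$$

**Proposition 3.3.** Let $0<t<1/12$.

(i) $Y$ is the inverse of $X$ near $\infty$.

(ii) $B$ is holomorphic off a real interval $I\subset(-\infty,1/2)$. The function $D$ changes sign across $I$, vanishes like a square root at its endpoints, and has no zero outside $I\cup(1-I)$.

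(iii) There are $L,\lambda>0$ such that
$$x-\tfrac12=\lambda\sum_{n\in\mathbb Z}\frac1{\sin3\zeta_n},\qquad \zeta_n=\zeta+2inL,$$
maps the cylinder $\{|\operatorname{Re}\zeta|<\pi/6\}/2iL\mathbb Z$ conformally onto $\widehat{\mathbb C}\setminus(I\cup(1-I))$. The left boundary corresponds to $I$, and
$$Y(x)-\tfrac12=z_L(\zeta):=\lambda\sum_{n\in\mathbb Z}\frac{1-2\rho+2\rho\cos\zeta_n}{\sin3\zeta_n}.\tag{3.6}$$

(iv) As $t\uparrow1/12$ we have $L\to\infty$. Both $\lambda=\frac{\sqrt3}2+O(q^2)$ and $\delta=6q+O(q^2)$ are convergent power series in $q=e^{-2L}$.

*Proof.* Each coefficient in $s$ of $X(m)-m$ is rational, has poles only at $0$ and $1$, and vanishes at $\infty$. Moreover $X(1-m)=1-X(m)$. The formal inverse $\widetilde Y$ of $X$ inherits these properties.

After an integration by parts and a change of variable in the residues, the right sides of (3.2) and (3.3) become $-[\widetilde Y]_-$ and $-\frac12[\widetilde Y^2]_-$. Hence (3.2) and the symmetry give $\widetilde Y=Y$. Then (3.3) reduces to
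$$xB-1=sB^2+s[WB]_-.\tag{3.7}$$

Let $\xi=x-\frac12$, and set
$$y_1=sB-\xi-\tfrac16,\qquad y_2=sW+\xi-\tfrac16,\qquad y_3=-y_1-y_2 .$$
By (3.7), $e=y_1^2+y_1y_2+y_2^2$ has no pole at $x=0$, order by order in $s$. The same is then true of $y_1y_2y_3=y_2^3-ey_2$. Both are even in $\xi$, so both are polynomials. We compute them by expanding at $\infty$, using $T_{0,1}=sM(t)$ and (2.1). The result is that $y_1,y_2,y_3$ are the roots of
$$\xi^2\big(y-\tfrac13\big)=\big(y+\tfrac\delta6\big)^2\big(y-\tfrac\delta3\big).\tag{3.8}$$
All these series converge for large $|x|$, so (i) and (3.8) hold for every $t<1/12$.

As a function of $y$, $\xi^2$ has two nonzero finite critical values $0<\xi_1^2<\xi_2^2$. They are attained in $(-\frac\delta6,\frac\delta3)$ and $(\frac13,\infty)$ respectively. For $\xi>0$, the branch $y_1\sim-\xi$ is the unique root below $-\delta/6$. It continues through the node at $\xi=0$, where $y_1=y_2=-\delta/6$ and $y_3=\delta/3$. Thus $y_1$ is holomorphic off $I=\{-\xi_2\le\xi\le-\xi_1\}$. On $I$, the roots $y_1$ and $y_3$ are complex conjugates. Since $D=y_1-y_3$, this proves (ii).

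Uniformize the complement of $I\cup(1-I)$ by the cylinder, with $\zeta=0$ at $\infty$. By reflection, $\xi$ is odd and $\xi(\zeta+\frac\pi3)=-\xi(\zeta)$. Its poles then determine the series in (iii).

The function $y=y_3$ is even, and continuation across the two slits gives $y_1(\zeta)=y(\zeta+\frac\pi3)$ and $y_2(\zeta)=y(\zeta-\frac\pi3)$. So $y$ is elliptic, and its residues are fixed by $y_1\sim-\xi$ and $y_2\sim\xi$. Together with $y_1+y_2+y_3=0$, this gives
$$y=\frac{2\lambda}{\sqrt3}\sum_n\frac{\sin\zeta_n}{\sin3\zeta_n}.$$
Now (3.6) follows from $Y-\frac12=(1-2\rho)\xi+\rho(y_2-y_1)$.

Finally, $\xi_1\to0$ and $\xi_2\to\sqrt3/2$ as $\delta\to0$, so $L\to\infty$. The identities $y(0)=\frac13$ and $y(iL)=\frac\delta3$ give the rest of (iv). ∎

## 4 Annular maps and a transmission problem

Write $\zeta=\sigma+i\tau$ and $m=\frac12+z_L(\zeta)$. We allow $L=\infty$, in which case only the term $n=0$ of (3.6) remains. Define
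$$\mathcal R_L=(-\tfrac\pi6,\tfrac\pi6)\times(0,L)\ \subset\ \mathcal S_L=(-\tfrac\pi6,\tfrac\pi4)\times(0,L).$$

### 4.1 Geometry of the change of variable

**Lemma 4.1.** The following holds for all large $L\le\infty$.

(i) The map $\zeta\mapsto m$ is injective on the closed cylinder. Its left boundary is mapped to a curve $\gamma\subset\{|m|<\frac12\}$, and its right boundary to $1-\gamma$. For $L=\infty$ we close both curves by adding the point $\frac12$.

(ii) The restriction of this map to $\mathcal R_L$ extends to a homeomorphism from $\mathcal S_L$ onto the lower half of the exterior of $\gamma$. The Dirichlet integral pulls back to $\int\nabla f\cdot K_L\nabla f$, where $K_L$ is symmetric, uniformly elliptic and equal to $\mathrm{Id}$ on $\mathcal R_L$. Moreover,
$$|K_L-\mathrm{Id}|\le Ce^{-\tau},\qquad |K_L-K_\infty|\le Ce^{3\tau-4L}.\tag{4.1}$$

*Proof.* First let $L=\infty$. We have
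$$z_\infty(\tfrac\pi6+i\tau)=\frac{\sqrt3}2\,\frac{1-\rho+\rho(\sqrt3\cosh\tau-1)-i\rho\sinh\tau}{\cosh3\tau}.$$
The real part decreases strictly in $|\tau|$, and the imaginary part has the sign of $-\tau$. So this is a simple loop through $0$.

Apart from $0$, the loop lies in the disk $\{\operatorname{Re}(1/z)>1\}$. This is clear for $\rho=0$. For $\rho=1$ it follows from $1/z_\infty=\frac2{\sqrt3}(\sin\zeta+\sin2\zeta)$, and convexity gives the other cases. Since $z_\infty$ is odd and has a single simple pole in the strip, the argument principle proves (i) for $L=\infty$.

For $1\le\tau\le L+1$ we have
$$z_L(\zeta)=4\rho\lambda e^{-2L}\sin2(\zeta-iL)+O(e^{-3\tau}).\tag{4.2}$$
The function $z_L$ is real on $\tau=L$. Hence
$$J_L(\sigma,\tau):=\frac{-\operatorname{Im}z_L(\zeta)}{4\rho\lambda e^{-2L}\sinh2(L-\tau)}=\cos2\sigma+O(e^{-\tau}).$$
Separating the terms $n=0$ and $n=-1$ of (3.6) from the others shows that $J_L-J_\infty=O(e^{3\tau-4L})$. The same bounds hold for derivatives.

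For $\tau\ge\tau_0$, with $\tau_0$ a large constant, $J_L$ therefore vanishes on a graph $\sigma=\sigma_L(\tau)$. In the $C^1$ sense,
$$\sigma_L-\tfrac\pi4=O(e^{-\tau}),\qquad \sigma_L-\sigma_\infty=O(e^{3\tau-4L}).$$

Consider the region $\{|\sigma|\le\sigma_L(\tau),\ \tau_0\le\tau\le L\}$. By (4.2) and Rouché's theorem, $z_L'$ vanishes there only at the two upper corners. Three sides are thus mapped monotonically onto a real segment, and the side $\tau=\tau_0$ is mapped to an approximate semicircle. So $z_L$ maps the region conformally onto an approximate half-disk.

On $\mathcal R_{\tau_0+1}$ we have $z_L=z_\infty(1+O(e^{-4L}))$, together with derivatives. With (4.2) and the case $L=\infty$, this proves (i).

For $\tau\ge\tau_0$, define the extension by stretching $[\frac\pi6,\frac\pi4]$ linearly onto $[\frac\pi6,\sigma_L(\tau)]$ and applying $\frac12+z_L$. It remains to map $[\frac\pi6,\frac\pi4]\times[0,\tau_0]$ onto a curvilinear triangle. Choose a bi-Lipschitz extension for $L=\infty$. For finite $L$, correct it by a fixed linear interpolation of the boundary displacement, which is $O(e^{-4L})$. This gives (ii). ∎

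### 4.2 The transmission problem

Let $\mathcal H_L$ consist of the pairs $f=(f_1,f_2)$ of functions on $\mathcal S_L$ and $\mathcal R_L$ that have square integrable gradients and agree on $\{\sigma=-\pi/6\}$. We work modulo a common additive constant, with norm $\|\nabla f\|_2$. Put
$$\mathcal E_L(f,\varphi)=\int_{\mathcal S_L}\nabla f_1\cdot K_L\nabla\varphi_1-\frac13\int_{\mathcal R_L}\nabla f_2\cdot\nabla\varphi_2 .$$

This symmetric form is indefinite. However, the involution $f^\sharp=(f_1,2f_1-f_2)$ preserves $\mathcal H_L$, and
$$\mathcal E_L(f,f^\sharp)\ge\frac13\int_{\mathcal S_L}\nabla f_1\cdot K_L\nabla f_1+\frac16\int_{\mathcal R_L}|\nabla f_2|^2.\tag{4.3}$$
By Lax–Milgram, the equation $\mathcal E_L(f,\cdot)=\ell$ has a unique solution for each bounded functional $\ell$. It satisfies $\|\nabla f\|_2\le C\|\ell\|$, uniformly in $L$.

Fix a smooth radial cutoff $\chi$, equal to $1$ near $\zeta=0$ and supported in $\{|\zeta|<\frac14\}$. Let $P_k=(1-\chi)\operatorname{Re}m^k$, and define
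$$\ell_{k,L}(\varphi)=\int_{\mathcal R_L}\varphi_1\,\Delta P_k .$$
The function $\Delta P_k$ is supported in $\{|\zeta|<\frac14\}$ and has integral zero. Let $f_{k,L}$ be the solution with source $\ell_{k,L}$.

We will use the following consequence of Green's formula. If $\varphi_1=\operatorname{Re}\sum_{j\ge0}\beta_jm^{-j}$ near $\zeta=0$ with real $\beta_j$, and $\varphi_1$ is harmonic on the support of $\chi$, then
$$\ell_{k,L}(\varphi)=-\pi k\beta_k.\tag{4.4}$$

**Proposition 4.2.** For $t<1/12$ sufficiently close to $1/12$,
$$\pi G_{k,k}(t)=\ell_{k,L}(f_{k,L})+\int_{\mathcal R_L}P_k\,\Delta P_k.\tag{4.5}$$

*Proof.* Let a dot denote $k\,\partial/\partial g_k$, evaluated at the weights of Lemma 3.1. Then $\dot A=\sum_jG_{j,k}m^{-j-1}$ and $\dot X\,dm=c\,\omega$, where
$$\omega=\dot A\,dm-d(m^k).$$
Differentiate (3.2) and (3.3). This marks one step of the cyclic walk and cuts the walk open there. By Lemma 3.1, the residues are convergent integrals over $|m|=\frac12$. We obtain, for large $x$,
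$$\dot B(x)=\frac1{2\pi i}\oint\frac{\omega}{x-X(m)},\qquad \big((1+\rho)x-3cB\big)\dot B=\frac1{2\pi i}\oint\frac{m\,\omega}{x-X(m)}.\tag{4.6}$$

By Lemma 4.1(i) and analytic continuation from $\infty$, $X$ inverts $Y$ on this circle. Its image $\Gamma$ is a Jordan curve that surrounds $I$ and leaves $1-I$ outside.

The first identity in (4.6) shows that $E=\dot B-\omega/dx$ extends holomorphically to the interior of $\Gamma$. The second shows the same for
$$\big((1+\rho)x-3cB\big)\dot B-Y(\dot B-E)=-\rho\,(D\dot B+sBE)+(x+cW)E .$$
Since $2sB=D+x-sW$, the function $D\,(\dot B+E/2)$ is holomorphic inside $\Gamma$.

By Proposition 3.3(ii), $\dot B$ therefore extends to the complement of $I$, and its two boundary values satisfy $\dot B_++\dot B_-=-E$. Moreover, $\dot B\,dx$ is holomorphic in $\zeta$ up to the boundary. It follows that $\dot A$ extends to the exterior of $\gamma$, and
$$\omega_+=(2\dot B_++\dot B_-)\,dx\quad\text{on }I.$$

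Let $\mathfrak a=\int_\infty^m\dot A$ and $\mathfrak b=\int_\infty^x\dot B$. These are single-valued, because both integrands vanish to second order at $\infty$. Since $\mathfrak b_-=\overline{\mathfrak b_+}$, on the side $\sigma=-\pi/6$ we have
$$\operatorname{Re}(\mathfrak a-m^k)=3\operatorname{Re}\mathfrak b+\text{const},\qquad \operatorname{Im}(\mathfrak a-m^k)=\operatorname{Im}\mathfrak b+\text{const}.$$

Set $f_1=\operatorname{Re}\mathfrak a-P_k$ and $f_2=3\operatorname{Re}\mathfrak b+\text{const}$. On that side $f_1=f_2$, and the Cauchy–Riemann equations give $\partial_\sigma f_1=\frac13\partial_\sigma f_2$. All other sides correspond to the real axis, where the normal derivatives vanish by symmetry. Hence $(f_1,f_2)=f_{k,L}$.

Finally, $\mathfrak a=-\sum_jG_{j,k}m^{-j}/j$, so (4.4) gives (4.5). ∎

## 5 The critical exponent

### 5.1 The infinite strips

For pairs of functions of $\sigma$, write
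$$\langle f,\varphi\rangle=\int_{-\pi/6}^{\pi/4}f_1\varphi_1-\frac13\int_{-\pi/6}^{\pi/6}f_2\varphi_2 .$$
Suppose that $K=\mathrm{Id}$ and that $\tau$ ranges over $\mathbb R$. A solution of the homogeneous equation of the form $e^{\pm\mu\tau}\Phi(\sigma)$ must have
$$\Phi=\big(\alpha\cos\mu(\tfrac\pi4-\sigma),\ \beta\cos\mu(\tfrac\pi6-\sigma)\big).$$
The two conditions at $\sigma=-\pi/6$ have a nonzero solution $(\alpha,\beta)$ exactly when
$$3\sin\tfrac{5\pi\mu}{12}\cos\tfrac{\pi\mu}3-\cos\tfrac{5\pi\mu}{12}\sin\tfrac{\pi\mu}3=\sin\tfrac{3\pi\mu}4+2\sin\tfrac{\pi\mu}{12}=0.\tag{5.1}$$

With $u=2\cos\frac{\pi\mu}6$, the left side factors as
$$\sin\tfrac{\pi\mu}{12}\,(u-1)(u^3+2u^2-u-3).$$
The two non-real roots of the cubic have negative real part. So the only zeros of (5.1) with $0\le\operatorname{Re}\mu<2$ are $0$ and the simple zero $\mu_0$.

Let $\Phi$ be the mode at $\mu_0$, normalized to equal $1$ at $\sigma=-\pi/6$. Testing its equation against constants gives $\langle\Phi,1\rangle=0$. Since the zero is simple,
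$$N:=\langle\Phi,\Phi\rangle=\frac12\,\frac{d}{d\mu}\Big(\tan\tfrac{5\pi\mu}{12}-\tfrac13\tan\tfrac{\pi\mu}3\Big)\Big|_{\mu=\mu_0}\ne0 .$$
Fix $b\in(\mu_0,2)$.

**Lemma 5.1.**

(i) There is $C_k\in\mathbb R$ such that $e^{b\tau}\nabla(f_{k,\infty}-C_ke^{-\mu_0\tau}\Phi)\in L^2$.

(ii) There is a pair $f^*$ with $e^{-\tau}\nabla(f^*-e^{\mu_0\tau}\Phi)\in L^2$ such that $\mathcal E_\infty(f^*,\varphi)=0$ for all $\varphi$ of bounded support. It satisfies $\ell_{k,\infty}(f^*)=2\mu_0NC_k$.

(iii) $C_k\ne0$ for some $k\ge1$.

*Proof.* We first work on the two-sided strips, with $K=\mathrm{Id}$ and a source $\varphi\mapsto\int Z\cdot\nabla\varphi$. Take Laplace transforms in $\tau$. The solution operator $Z\mapsto\nabla f$ becomes a family $\mathsf R(\mu)$ of operators on the cross-section, obtained by inverting the form $\langle f',\varphi'\rangle-\mu^2\langle f,\varphi\rangle$.

By the computation in (4.3), $\mathsf R(\mu)$ is uniformly bounded for imaginary $\mu\ne0$. The analytic Fredholm theorem then makes $\mathsf R$ meromorphic, with poles only at zeros of (5.1). The uniform bound rules out a pole at $0$. At $\mu_0$ the pole is simple, because the kernel is spanned by $\Phi$ and $N\ne0$. For large $|\operatorname{Im}\mu|$, a bounded real part perturbs the form by a relative amount $O(1/|\operatorname{Im}\mu|)$, so $\mathsf R$ remains bounded.

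Suppose now that $Z$ is supported in $\tau\ge0$ and that $e^{\beta\tau}Z\in L^2$, where $\beta\in\{1,b\}$. Move the inversion contour to $\operatorname{Re}\mu=\beta$. For $\beta=1$ we get
$$\|e^\tau\nabla f\|_2\le C\|e^\tau Z\|_2.\tag{5.2}$$
For $\beta=b$ we get the analogous bound after subtracting a multiple of $e^{-\mu_0\tau}\Phi$.

Next consider a finite-energy solution for $\mathcal E_\infty$, and multiply it by a cutoff that vanishes near $\tau=0$. The product solves the two-sided problem with two additional sources. One is $O(e^{-\tau}|\nabla f|)$, by (4.1). The other has bounded support and vanishes on constants, so it is of divergence form by the Poincaré inequality. This proves (5.2) for $\mathcal E_\infty$.

For $f=f_{k,\infty}$, we conclude that the first additional source lies in $e^{-2\tau}L^2$. Repeating the argument with $\beta=b$ gives (i).

The solution operator for $\mathcal E_\infty$ is symmetric. By duality, (5.2) therefore also holds with the weight $e^{-\tau}$. By (4.1) and $\langle\Phi,1\rangle=0$, the pair $e^{\mu_0\tau}\Phi$ solves the equation up to a divergence-form source of size $O(e^{(\mu_0-1)\tau})$. As $\mu_0<2$, we can solve for a correction, and this gives $f^*$.

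Normalize $f=f_{k,\infty}$ to tend to $0$ at infinity. Let $\chi_R(\tau)$ decrease from $1$ to $0$ on $[R,R+1]$. Then
$$\ell_{k,\infty}(f^*)=\mathcal E_\infty(f,\chi_Rf^*)-\mathcal E_\infty(f^*,\chi_Rf)=\int\chi_R'\big(\langle\partial_\tau f,f^*\rangle-\langle\partial_\tau f^*,f\rangle\big)\,d\tau+o(1).$$
As $R\to\infty$, the right side tends to $2\mu_0NC_k$. This proves (ii).

Suppose that all the $C_k$ vanish. By (ii) and (4.4), $f_1^*$ is then constant near $m=\infty$. Since it is harmonic in $m$, it is constant everywhere. This contradicts its growth, so (iii) holds. ∎

### 5.2 Long rectangles

Let $\mathcal G_k(L)$ denote the right side of (4.5).

**Proposition 5.2.** The function $\mathcal G_k$ extends analytically to $\{\operatorname{Re}L>L_*,\ |\operatorname{Im}L|<1\}$ for some $L_*$. On this set, for some $\varepsilon>0$,
$$\mathcal G_k(L)=\mathcal G_k(\infty)+2\mu_0NC_k^2\,e^{-2\mu_0L}+O\big(e^{-(2\mu_0+\varepsilon)\operatorname{Re}L}\big).\tag{5.3}$$

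*Proof.* We drop the index $k$ from $\ell$ and $f$.

*Step 1: real $L$.* The last term of (4.5) and the functional $\ell_L$ differ from their limits by $O(e^{-4L})$. Consider the trial pair and its residual,
$$h=f_\infty+C_ke^{-2\mu_0L}f^*\quad(\tau<L),\qquad r=\ell_L-\mathcal E_L(h,\cdot).$$
By symmetry of $\mathcal E_L$ and by (4.3),
$$\ell_L(f_L)=\ell_L(h)+r(h)+O(\|r\|^2).\tag{5.4}$$
On a unit slab at height $\tau\le L$, the $L^2$ norm of $\nabla h$ is $O(e^{-\mu_0\tau})$. The residual has three parts.

The first is $\ell_L-\ell_\infty=O(e^{-4L})$.

The second comes from $K_L-K_\infty$. By (4.1), its norm is $O(e^{-(1+\mu_0)L})$. Its value at $h$ is $O(e^{-4L})$, since $2\mu_0>3$.

The third is the residual for the coefficients $K_\infty$ on $\{\tau<L\}$. It vanishes on constants and on test pairs supported away from $\tau=L$. It can therefore be evaluated on the last unit slab, using a cutoff and the Poincaré inequality. On that slab, Lemma 5.1 shows that
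$$h=2C_ke^{-\mu_0L}\cosh\big(\mu_0(L-\tau)\big)\Phi$$
up to a term whose gradient is $O(e^{-bL})$ in $L^2$. The displayed pair solves the equation for $K=\mathrm{Id}$, including the Neumann condition at $\tau=L$. So the third part has norm $O(e^{-bL})$, and its value at $h$ is $O(e^{-(b+\mu_0)L})$.

Inserting these bounds and Lemma 5.1(ii) into (5.4), we obtain (5.3) for real $L$, with $\varepsilon=b-\mu_0$.

*Step 2: complex $L$.* Fix $H>1$ and let $L_0$ be real and large. Transfer the problem of length $L$ to $\mathcal H_{L_0}$ by the substitution
$$\tau=\tau_0+(\tau'-\tau_0)\frac{L-\tau_0}{L_0-\tau_0}\qquad(\tau'\ge\tau_0).$$

The coefficients, the source and the last term of (4.5) extend analytically to the disk $|L-L_0|<H$. For $\tau\le\tau_0$, they are convergent series in $e^{-2L}$. For $\tau\ge\tau_0$, write $2i\operatorname{Im}z_L=z_L(\sigma+i\tau)-z_L(\sigma-i\tau)$ in the definition of $J_L$. The estimate $J_L=\cos2\sigma+O(e^{-\operatorname{Re}\tau})$ persists, because $\arg(L-\tau)$ is small under the substitution. The implicit function theorem then extends $\sigma_L$.

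As $L_0\to\infty$, these coefficients differ from their values at $L_0$ by $o(1)$, uniformly on the disk. By (4.3) and a Neumann series, $\mathcal G_k$ is analytic and uniformly bounded there.

The remainder in (5.3) is thus bounded on the disk, and it is $O(e^{-(b+\mu_0)L_0})$ on the real diameter. Seen from $L_0+iy$ with $|y|\le1$, the diameter has harmonic measure $1-O(1/H)$ in the half-disk. For large $H$, the two-constants theorem gives (5.3) with $\varepsilon=(b-\mu_0)/2$. ∎

### 5.3 Proof of Theorem 1.1

By Proposition 3.3(iv),
$$e^{-2\mu_0L}=(\delta/6)^{2\theta}\big(1+O(\delta)\big),$$
and $|\operatorname{Im}L|<1$ when $t$ is near $1/12$ and $|\arg(1-12t)|<\pi$. In that slit neighborhood, Propositions 4.2 and 5.2 give, for some $\varepsilon>0$,
$$G_{k,k}(t)=G_{k,k}(\tfrac1{12})-\kappa_k(1-12t)^\theta+O\big(|1-12t|^{\theta+\varepsilon}\big).$$
Here $\kappa_k$ is a nonzero constant times $C_k^2$.

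Since $G_{k,k}$ increases in $t$, we have $\kappa_k\ge0$. By Lemma 5.1(iii), $\kappa_k>0$ for some $k$. Lemma 2.1(ii) then forces $\kappa_1>0$.

By Lemma 2.1(iii), $G_{1,1}$ has no other singularity on $|t|=1/12$. The transfer theorem [FO90] now yields
$$[t^n]\,G_{1,1}=\frac{\kappa_1}{|\Gamma(-\theta)|}\,12^nn^{-1-\theta}\big(1+O(n^{-\varepsilon})\big).$$
Together with Lemma 2.1(i) and (2.1), this gives the asymptotics of $p_n$.

It remains to prove transcendence. The cubic $w^3+2w^2-w-3$ is irreducible and has discriminant $-31$, so $w$ has non-real conjugates. If $\theta$ were rational, all conjugates of $w=2\cos(\pi\theta/3)$ would be real. Hence $\theta$ is irrational. Since $(-1)^{\theta/3}=e^{i\pi\theta/3}$ is algebraic, the Gelfond–Schneider theorem shows that $\theta$ is transcendental. ∎
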